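\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{nt}{Remark}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cons}{Corollary}
\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\proofof}[1]{\medskip\noindent{\bf Proof} (of #1).\ }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\oo}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cW}{{\cal W}}
\newcommand{\da}{{\mathbb A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Fr}{\mathop{\rm Fr}\nolimits}
\newcommand{\Spec}{\mathop{\rm Spec}}
\newcommand{\fil}{\mathop{\rm fil}\nolimits}
\newcommand{\res}{\mathop{\rm res}}
\newcommand{\rk}{\mathop{\rm rk}}

\begin{document}
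\title{Tate's formula for wildly ramified characters\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $U$ be a smooth variety of dimension $n$ over a finite field $k$ with $q$
elements and of odd characteristic $p$, and let $\chi$ be a character of finite
order of $\pi_1(U)$. The constant in the functional equation of the
$L$-function of $\chi$ is
$$
\ve(U,\chi)=\prod_i\det\bigl(-\Fr,\,H^i_c(U_{\bar k},\chi)\bigr)^{(-1)^{i+1}} .
$$
For a curve, Tate's thesis computes this number by means of ideles. To treat
$L$-functions of higher dimensional varieties in the same way is a basic aim of
the adelic theory of A.~N.~Parshin \cite{Pa}. For $p\ge5$ we compute
$\ve(U,\chi)$ for {\em every} character of a surface, however wild its
ramification, and in any dimension for every character which is clean in the
sense of K.~Kato. The formula is exact. It consists of Gauss sums and of symbols
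in the local fields of polar curves.

The first section attaches a differential form $\omega$ to the Witt vector which
defines $\chi$. We twist $\chi$ by an oscillating factor, place it in a family
with two parameters, and study the nearby cycles of this family.
(See propositions~\ref{pisol}, \ref{pnull} and~\ref{ptame}.)

In the second section we define a local constant $\ve_x(\chi,g)$ for a function
$g$ and a point $x$ at which $dg$ is proportional to $\omega$. We prove that it is
the local $\ve$-factor of the vanishing cycles of $g$ with coefficients in $\chi$.
(See theorem~\ref{t1}.) The method of stationary phase need not give the
vanishing cycles themselves, but it gives their determinant exactly. The main step
is to show that the error is a character which is trivial along one axis of the
parameter plane and tame along the other, and hence trivial.

D.~V.~Osipov \cite{Os} expressed by local formulas the direct images of
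differentials and symbols from a surface to a curve. His maps on symbols are dual
to the inverse image of characters, whereas theorem~\ref{t1} concerns the direct
image of characters. (See corollary~\ref{c1}.) In higher dimensions, exact
formulas for $\ve(U,\chi)$ were found by S.~Saito \cite{SS} in the unramified case
and by T.~Saito \cite{TS} in the tame case. For arbitrary sheaves, Umezaki, Yang
and Zhao \cite{UYZ} determined the effect of an unramified twist, Guignard
\cite{Gu} factored the constant by means of iterated vanishing cycles, and
Takeuchi \cite{T1} proved a product formula modulo roots of unity. The symbols
below are roots of unity, so that formula does not see them. Takeuchi \cite{T2}
also computed the local factors exactly for the constant sheaf and asked for an
extension to other sheaves. For $n=1$ our calculation is close to that of Abbes and
Saito \cite{AS2}.

The third section derives the global formula from the local one by Laumon's
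Fourier transform. (See theorem~\ref{t2} and its corollaries.) When $\chi$ is
given by one global Witt vector, the formula reduces to a product over the zeros
of $\omega$. (See theorem~\ref{t3}.)

We do not treat $p=2$, and for $p=3$ we obtain only part of the result. In
dimensions $n\ge3$ every character is expected to become clean on a suitable
compactification, but we do not prove this.

\section{Witt vectors and nearby cycles.}
\subsection{Clean characters.}\label{ss1}

Fix a prime $\ell\ne p$ and identify characters with $\ell$-adic sheaves of rank
one. Arguments with sheaves are made over finite quotients of a ring of
$\ell$-adic integers, and then we pass to the limit. By $\Fr$ we mean the
geometric Frobenius, and local reciprocity sends uniformizers to $\Fr$. The rank
and the determinant of a complex are the alternating ones.

Fix $m$ and a faithful character of $W_m({\mathbb F}_p)$. A Witt vector
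$a=(a_0,\dots,a_{m-1})$ defines an Artin--Schreier--Witt sheaf $\cL(a)$. Since
$\cL(Fa)=\cL(a)$, the components of $a$ may be taken in the perfection of the
structure sheaf. Put $\cL_\psi(f)=\cL(V^{m-1}f)$, and let $\psi$ be the
corresponding additive character of $k$. For a character $\alpha$ of $k^*$ let
$\cK_\alpha(f)$ be the Kummer sheaf with trace function $\alpha(f)$, and put
$G(\alpha)=\sum_{z\ne0}\alpha(z)\psi(z)$. The quadratic character is denoted by
$\kappa$.

Put $P_l=p^{m-1-l}$, $P=P_0$ and
$$
\omega=\omega_a=\sum_l a_l^{P_l-1}\,da_l .
$$
The map $a\mapsto\omega_a$ is additive and kills $Fa$, and
$\omega_{[c]a}=c^P\omega_a$ for a constant $c$. Give $a_l$ and $\delta_l$ the
weight $p^l$. The ghost components show that the $l$-th component $Q_l$ of the
Witt vector $(a_l+\delta_l)_l-(a_l)_l$ is a polynomial of weight $p^l$, and that
\begin{equation}\label{witt}
Q_l\in(\delta),\qquad
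Q_{m-1}\equiv\sum_l a_l^{P_l-1}\delta_l \pmod{(\delta)^2}.
\end{equation}
(Compare with \cite{AS1}.)

Let $X$ be smooth, let $D=\sum D_i$ be a divisor with simple normal crossings,
and let $U=X\setminus D$. Denote by $\cF$ the extension of $\chi$ by zero, and by
$\chi'$ the part of $\chi$ of order prime to $p$. For an effective divisor
$R=\sum r_iD_i$ let $Z$ be its support and $t^R$ its local equation. We write
$a\in\fil_R$ if all the functions $t^Ra_l^{P_l}$ are regular. Put
$\omega_0=t^R\omega$.

\begin{defin}[Clean characters]\label{dclean}
Let $D=D'+D''$, where $r_i$ is positive and divisible by $p$ for all components of
$D''$. Put $E=\Omega^1_X(\log D')$. The character $\chi$ is {\em clean with
respect to $D'$} if locally $\chi=\chi'\cL(a)$, where $a\in\fil_R$ and $\omega_0$
is a section of $E$ without zeros on $Z$.
\end{defin}

Two choices of $a$ differ by $(F-1)c$ with $c\in\fil_{[R/p]}$, so $\omega_0|_Z$
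does not depend on $a$. The case $D'=D$ is that of Kato \cite{K2}, and the general
notion is due to Yatagawa \cite{Ya}.

Let $T$ be a component of $\bigcap_{i\in I}D_i$, where the $D_i$ are components of
$D'$. (For $I=\emptyset$ it is a component of $X$.) Let $N_T$ be the set of points
of $T\cap Z$ at which the residues of $\omega_0$ along all $D_i$, $i\in I$, vanish.
We shall use the following condition.
\begin{itemize}
\item[(G)] For every $T$ we have $N_T\ne T$. If $N_T$ contains a component of
$T\cap D''$, then $p$ divides $r_i$ for all $i\in I$.
\end{itemize}

\begin{prop}\label{pclean}
Let $\chi$ be clean in the sense of Kato, that is, let its refined Swan conductor
have no zeros on the support of its Swan divisor $R$. Then $\chi$ is clean with
respect to $D$. After blowing up strata of $D$, it is clean with respect to a
divisor $D'$ for which {\rm (G)} holds.
\end{prop}
\proof
Recall from \cite{K1} that for $a\in\fil_{R'}$ the restriction of the logarithmic
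form $t^{R'}\omega$ to $D_i$ is zero if $r'_i>r_i$, and is the refined Swan
conductor up to sign if $r_i'=r_i>0$. So we have to find $a\in\fil_R$ on a small
affine open set. Start with $a\in\fil_{R'}$, $R'\ge R$, and suppose that
$N=r_1'>r_1$. For $P_l\mid N$ put $u_l=(t_1^{N/P_l}a_l)|_{D_1}$, where $t_1$ is an
equation of $D_1$. Then
$$
\sum_l\bigl(u_l^{P_l-1}du_l-(N/P_l)\,u_l^{P_l}\,d\log t_1\bigr)=0 .
$$
Hence $u_l=0$ if $p\nmid N/P_l$. Applying powers of the Cartier operator, we get
$du_l=0$ for all $l$, so $u_l=v_l^p$. Lift the $v_l$ without increasing their
poles and put $c_l=t_1^{-N/pP_l}v_l$, the other components of $c$ being zero.
By~(\ref{witt}), $a-(F-1)c\in\fil_{R'-D_1}$. Induction gives the first assertion.

Let $D''$ be the sum of the components of $Z$ along which the residue of
$\omega_0$ vanishes identically. Suppose that $p\nmid r_i$, and let $T'$ be a
stratum of $D$ contained in $D_i$. On $T'$ we have
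$\omega_0=du-u\sum r_l\,d\log t_l$ with $u=t^Ra_{m-1}$. If the residue along $D_i$
vanished on $T'$, then $u$ and hence $\omega_0$ would vanish on $T'$, which is
impossible. Therefore $\chi$ is clean with respect to $D'=D-D''$, and the second
half of (G) holds.

If $N_T=T$, blow up $T$. (Such blow-ups are also used in \cite{Ya}.) The
logarithmic cotangent bundle is unchanged, so $\chi$ remains clean in the sense of
Kato. The exceptional divisor belongs to the new $D''$, so the number of strata of
$D'$ decreases. After finitely many steps (G) holds.
\qed

\subsection{Null complexes.}

Let $Y$ be a scheme of finite type over an affine noetherian scheme $S$, and let
$\cA$ be a complex on $Y$. A {\em transform} of $\cA$ is a complex obtained from it
by finitely many inverse and direct images along maps
$Y\times_SS_1\to Y\times_SS_2$ induced by morphisms of affine $S$-schemes.

\begin{defin}
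The complex $\cA$ is {\em null} at a point $y\in Y$ if all its transforms on $Y$
have zero stalk at $y$.
\end{defin}

At such a point $\cA$ is locally acyclic over $S$ and its nearby cycles vanish. If
$\pi$ is proper and $\cA$ is null on $\pi^{-1}(y)$, then $R\pi_*\cA$ is null at
$y$ by proper base change. The next lemma is the translation argument of Katz and
Laumon \cite{KL}.

\begin{lemma}\label{ltrans}
Let $\varphi$ be a smooth $S$-morphism to $Y$ from an \'etale neighbourhood of
$y\times\da^1$ in $Y\times\da^1$, equal to the projection on $y\times\da^1$. Suppose
that $\varphi^*\cA\simeq{\rm pr}^*\cA\otimes\cL$, where $\cL$ is lisse and
restricts on $\bar y\times\da^1$ to $\cL_\psi(cz)$ with $c\ne0$. Then $\cA$ is null
at $y$.
\end{lemma}
\proof
By smooth base change and the projection formula, the same isomorphism holds for
every transform. Its stalk $M$ at $y$ therefore satisfies
$M\simeq M\otimes\cL_\psi(cz)$ on $\bar y\times\da^1$, and $M=0$.
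\qed

\begin{prop}\label{pisol}
Let $S$ be a henselian local $k$-scheme with residue field $k$, let $X$ be affine,
and let $x\in X(k)$. Let $\cA$ be a bounded constructible complex of finite
Tor-dimension on $X\times S$, null at all points of the closed fibre except $x$.
Let $B$ be the henselization of $X\times S$ at $x$, and let $\cV$ be the direct
image of $\cA$ under $B\to S$.
\begin{enumerate}
\item For a geometric point $t$ of $S$ and a transform $\cA'$ on $X\times S_{(t)}$
we have $R\Gamma(B\times_SS_{(t)},\cA')=R\Gamma(B\times_St,\cA')$. In particular,
$\cV_t=R\Gamma(B\times_St,\cA)$.
\item The complex $\cV$ is constructible, with perfect stalks. It is lisse on
every open set over which $\cA$ is locally acyclic.
\end{enumerate}
\end{prop}
\proof
We use a device of Deligne \cite{De}. Choose a compactification $\bar X$ of $X$ and
extend $\cA$ by zero. Let $C$ be a complex on $\bar X\times S$ which vanishes on
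$X\setminus x$ in the closed fibre. By proper base change, $R\Gamma(B,C)$ is a
direct summand of $R\Gamma(\bar X\times S,C)$.

Take for $C$ the direct image of the cone of the map from $\cA'$ to its
restriction to the fibre over $t$. Its global cohomology is zero by proper base
change over $S_{(t)}$, and the first assertion follows. Take for $C$ the direct
image of $\cA|_{\bar X\times S_{(t)}}$. We see that $\cV_t$ is a direct summand of
$R\Gamma(\bar X\times t,\cA)$. So it is perfect, and the cohomology sheaves of $\cV$
are quotients of constructible sheaves.

Finally, let $h:t'\to S_{(t)}$ be a geometric point and $\cA'=Rh_*h^*\cA$. Local
acyclicity means that $\cA'=\cA$ on the fibre over $t$. Then the first assertion
shows that the specialization map $\cV_t\to\cV_{t'}$ is an isomorphism.
\qed

\subsection{A family with two parameters.}\label{ss3}

Until the end of section~2 the character $\chi$ is clean with respect to $D'$, and
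$X$ is a small affine open set. Thus $a$ is defined on $X$, there are \'etale
coordinates $t_1,\dots,t_n$, and each component of $D$ has the form
$D_i=\{t_i=0\}$. Put $\partial_i=\partial/\partial t_i$. If $X$ is a neighbourhood
of a rational point of all the $D_i$, which we assume, then
$$
\chi'=\chi_0\prod\cK_{\alpha_i}(t_i)
$$
with $\chi_0$ unramified and with characters $\alpha_i$ of $k^*$.

Fix a function $g$ on $X$. Let $S$ be an integral affine noetherian $k$-scheme
with two non-zero functions $\rho$ and $\theta$. Put
$$
\mu=\rho/\theta,\qquad \lambda=1/\theta,\qquad
b=[\mu^{1/P}]\,a+V^{m-1}(\lambda g),\qquad \Theta=\mu\omega+\lambda\,dg .
$$
Let $\cA$ be the extension by zero of $\chi'\cL(b)$ from
$U\times\{\rho\theta\ne0\}$ to $X\times S$. We keep this notation for its inverse
images on blow-ups of $X\times S$.

\begin{lemma}\label{lcrit}
Let $Y$ be an open part of such a blow-up, $y\in Y$, and let $\Delta$ be a function
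on $Y$. Fix $i$, and put $t_i^*=t_i$ if $r_i>0$ and $t_i^*=1$ otherwise. Suppose
that:
\begin{enumerate}
\item the functions $\Delta$, $\lambda\Delta^2$, $\mu t^{-R}(\Delta/t_i^*)^2$, and
also $\Delta/t_i$ if $t_i$ defines a component of $D$, are regular and vanish at
$y$;
\item the function $\Delta\,\Theta(\partial_i)$ is a unit at $y$;
\item for some function $e$ vanishing at $y$, the substitution
$t_i\mapsto t_i+z\Delta$ extends to $Y$, is the identity modulo $e$, and multiplies
$e$ by a unit.
\end{enumerate}
Then $\cA$ is null at $y$.
\end{lemma}
\proof
The substitution gives a map $\varphi$ from an \'etale neighbourhood of
$y\times\da^1$ to $Y$. By the third condition, $(\varphi,z)$ induces a surjective,
hence bijective, endomorphism of the $e$-adic completion of $Y\times\da^1$. So
$\varphi$ is smooth near $y\times\da^1$.

Put $\epsilon=z\Delta/t_i^*$. By Taylor's formula and (\ref{witt}), the components
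$Q_l$ of $\varphi^*a-a$ satisfy
$$
t^RQ_l^{P_l}\in(\epsilon^{P_l}),\qquad
t^RQ_{m-1}\equiv z\Delta\,\omega_0(\partial_i)\pmod{\epsilon^2}.
$$
Also $\varphi^*g-g\equiv z\Delta\,\partial_ig\pmod{\Delta^2}$. By the first
condition, $\varphi^*b-b$ is regular and restricts on $y\times\da^1$ to
$V^{m-1}(z\Delta\Theta(\partial_i))$. The sheaf $\chi'$ changes by a lisse factor
which is trivial on $y\times\da^1$. Now apply lemma~\ref{ltrans}.
\qed

Let $Y$ be the blow-up of the ideal $(\rho,t^R)$. The complex $\cA$ on $X\times S$
is the direct image of the complex $\cA$ on $Y$. There are two charts,
$\rho=wt^R$ and $t^R=w'\rho$. Put $e=\theta$ on the first and $e=\theta w'$ on the
second. Then $e\Theta$ is a regular section of $E$, equal to $w\omega_0+dg$ and to
$\omega_0+w'dg$ respectively.

\begin{prop}\label{pnull}
Let $y\in Y$ be a point at which $e=0$ and $e\Theta\ne0$. If $y$ lies over $D''$,
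assume that $\rho$ divides $\theta$. Then $\cA$ is null at $y$. In particular, $\cA$
is locally acyclic over the open set $\rho\theta\ne0$.
\end{prop}
\proof
Put $\tau_i=t_i$ for the components of $D'$ and $\tau_i=1$ for the other
coordinates. Choose $i$ such that $\tau_ie\Theta(\partial_i)$ is a unit at $y$, and
take $\Delta=\tau_ie$. The functions $\lambda e$ and $\mu t^{-R}e$ are regular. So
lemma~\ref{lcrit} applies, unless $t_i$ defines a component of $D''$ which contains
the image of $y$. In that case $\theta=\rho\nu$, and $e$ is $\nu wt^R$ or
$\nu t^R$. As $r_i\ge3$, the function $e/t_i^2$ is regular and vanishes at $y$, and
the lemma applies with $e/t_i$ in place of $e$.

Where $\rho\theta\ne0$, this proves nullity on $Z$. Outside $Z$ the complex $\cA$
is an inverse image from $X$ twisted by a lisse sheaf.
\qed

\begin{prop}\label{ptame}
Let $D''=\emptyset$ and $S=\Spec k'[[\rho]]$, where $k'$ is a field and
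$\theta\in k'^*$. Then wild inertia acts trivially on the nearby cycles of $\cA$.
\end{prop}
\proof
It is enough to prove this on $Y$. Where $w'=0$ the nearby cycles vanish by
proposition~\ref{pnull}. On the first chart $b$ is regular, so $\cL(b)$ is lisse.
The equation $\rho=wt^R$ is log smooth over $S$ for the divisor $D+\{w=0\}$,
because $w$ has exponent one, and $\chi'$ is tame. Nakayama \cite{Na} proved that,
on a log smooth scheme over a trait, wild inertia acts trivially on the nearby
cycles of the direct image of a lisse sheaf tame along the boundary. The same
holds for the extension by zero, since nearby cycles commute with duality
\cite[\S4]{I1}.
\qed

\section{Local constants and symbols.}

Let $x$ be a closed point of $X$. We replace $k$ by $k(x)$, so that all Gauss sums
in this section are taken over $k(x)$.

Let $K'$ be a field with non-zero elements $\rho$, $\theta$. Consider $\Theta$ as a
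section of $\Omega^1(\log D)$ on $(X\setminus Z)_{K'}$. Let $\gamma$ be a simple
zero of this section. Its residue field $K_\gamma$ is separable over $K'$. Put
$I=\{i:\gamma\in D_i\}$ and write $\Theta=\sum B_i\,dt_i$. That the zero is simple
means that
$$
B_i(\gamma)\ne0\quad(i\in I),\qquad
h_\gamma=\det\bigl(\tfrac12\,\partial_lB_j(\gamma)\bigr)_{j,l\notin I}\ne0 .
$$
Put $G_\gamma=G(\kappa)^{n-|I|}\prod_{i\in I}G(\alpha_i)$, and define two
characters of the Galois group of $K_\gamma$:
\begin{eqnarray}
\chi_\gamma&=&\Bigl(\chi'\,\cL([\mu^{1/P}]a)\prod_{i\in I}
\cK_{\alpha_i}(t_iB_i)^{-1}\Bigr)\Big|_\gamma ,\nonumber\\
\eta_\gamma&=&\chi_\gamma\cdot\cL_\psi(\lambda g(\gamma))\cdot
\cK_\kappa(h_\gamma)\cdot\bigl((-1)^nG_\gamma\bigr)^{\deg}.\label{eta}
\end{eqnarray}
Here $c^{\deg}$ is the character which comes from $k$ and has the value $c$ on
$\Fr$. The product in the first line is unramified along $D_i$ for $i\in I$, so its
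restriction makes sense.

Now take $K'=K=k((\theta))$ and $\rho=\theta$. Then
$\Theta=\omega+dg/\theta$, and $\chi_\gamma=\chi|_\gamma$ if $\gamma$ lies in $U$.
The zeros of $\Theta$ which specialize to $x$ will be called the {\em branches} at
$x$. They lie on the polar curve, on which $dg$ is proportional to $\omega$, and
on them $\theta=-dg/\omega$.

\begin{defin}[Characteristic points]\label{dchar}
A point $y$ is {\em characteristic} for $g$ if $dg(y)=0$ in the fibre of $E$, or if
$y\in Z$ and $dg(y)$ is a multiple of $\omega_0(y)$. An isolated characteristic
point $x$ is {\em admissible} in the following two cases.
\begin{enumerate}
\item We have $x\notin D''$, and all the branches at $x$ are simple zeros.
\item We have $x\in D''$ and $p\ge5$; the prime $p$ divides $r_i$ for all
$D_i\ni x$; and for some $w_0\in k^*$ the section $w_0\omega_0+dg$ of $E$ has a
simple zero at $x$.
\end{enumerate}
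\end{defin}

In the second case $t^R$ is a $p$-th power. Hence $w=\theta/t^R$ has zero
differential. It reduces to $w_0$ on every branch, so the branches are again
simple zeros.

\begin{defin}[The local constant]\label{dloc}
For an admissible point $x$ put $d_x=\sum_\gamma[K_\gamma:K]$ and
\begin{equation}\label{loc}
\ve_x(\chi,g)=\prod_\gamma\;\chi_\gamma(\theta)\,
(h_\gamma,\theta)_{K_\gamma}\,(\delta_\gamma,\theta)_K\,
\bigl((-1)^{n+1}G_\gamma\bigr)^{[K_\gamma:K]} .
\end{equation}
Here $\gamma$ runs over the branches at $x$, $\delta_\gamma$ is the discriminant of
$K_\gamma/K$, and $(\,,)$ is the quadratic Hilbert symbol.
\end{defin}

\begin{nt}{\em
The number $\chi_\gamma(\theta)$ is computed by tame symbols and by Witt's residue
formula for $a\,d\log[\theta]$. Let $X$ be a surface, and let $\gamma$ lie in $U$
and sweep out a curve $C$. Then $\chi_\gamma(\theta)$ is the value of $\chi$ on an
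element of $K_2(K_{x,C})$, so the symbols in (\ref{loc}) are values of $\chi$ on
$K_2$-adeles in the sense of \cite{Os}.}
\end{nt}

Let $\Psi_x$ be the stalk at $x$ of the nearby cycles of
$\cF\otimes\cL_\psi(g/\theta)$ over $\Spec k[[\theta]]$. Let
$\Phi_x=R\Phi_g(\cF)_x[n-1]$ be the shifted vanishing cycles of $g$, and let $t$
be the coordinate on the target of $g$. Put
$$
W_x=\bigoplus_\gamma{\rm Ind}_{K_\gamma/K}\,\eta_\gamma .
$$

\begin{theo}\label{t1}
At an admissible point $x$, the complex $\Psi_x[n]$ and the representation $W_x$ of
${\rm Gal}(K^{sep}/K)$ have the same rank and the same determinant. The total
dimension of $\Phi_x$ is $d_x$, and its Deligne--Langlands constant is
$$
\ve_0(\Phi_x,dt)=\ve_x(\chi,g).
$$
At a point which is not characteristic, $\Psi_x$ and $\Phi_x$ vanish.
\end{theo}

We first give a consequence. Local constants are normalized as in
\cite[3.1.5]{La}.

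\begin{cons}[Direct images.]\label{c1}
Let $f$ be a proper morphism from a smooth variety to a smooth curve $C$, and let
$\tau$ be a local parameter at a point $s\in C$. Suppose that $\chi$ is clean with
respect to $D'$ and that all characteristic points of $g=\tau\circ f$ on
$f^{-1}(s)$ are admissible. Then
$$
\ve(C_{(s)},Rf_*\cF,d\tau)=\prod_{f(x)=s}\ve_x(\chi,g)^{(-1)^{n-1}} .
$$
\end{cons}
\proof
On $C_{(s)}$ the complex $Rf_*\cF$ is an extension of the vanishing cycles, extended
by zero, by a geometrically constant complex. The latter has constant $1$ with
respect to $d\tau$.
\qed

\begin{nt}{\em
Outside $D''$ the condition on the branches is only a condition on the choice of
$a$. Adding $V^{m-1}h$ to $a$, with $h(x)=0$, does not change $\chi$ on the
henselization at $x$. If $h$ is a general polynomial of degree two in the
coordinates, all branches become simple. (See the proof of
proposition~\ref{pgen}.) So after a finite extension of $k$, theorem~\ref{t1}
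applies to every isolated characteristic point outside $D''$.}
\end{nt}

The proof of theorem~\ref{t1} needs two lemmas. In the first, $K'$ is a complete
discrete valuation field and $\gamma$ is a simple zero which is integral and
rational over $K'$. Let $\nu_1,\dots,\nu_n$ be non-zero elements of the maximal
ideal. Consider the polydisc around $\gamma$ given by
\begin{equation}\label{disc}
t_i=\nu_iz_i\quad(i\in I),\qquad t_j=t_j(\gamma)+\nu_j^{1/2}z_j\quad(j\notin I),
\qquad |z|\le1 .
\end{equation}
We assume that $|\nu_j|^{1/2}<|t_j(\gamma)|$ whenever $j\notin I$ and $t_j$
defines a component of $D$. The coordinates $z$ give a smooth model of the
polydisc with special fibre $\da^n$.

\begin{lemma}\label{ldisc}
Suppose that $b-b(\gamma)$ is integral on the polydisc and reduces to
$V^{m-1}(\sum_{i\in I}\beta_iz_i+Q)$. Here $\beta_i\ne0$, and $Q$ is a sum of
non-degenerate quadratic forms in disjoint groups of variables with equal $\nu_j$,
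involving all $z_j$, $j\notin I$. Then the nearby cycles of $\cA$ on the model
satisfy
$$
R\Gamma_c(\da^n,R\Psi\cA)\simeq R\Gamma(\da^n,R\Psi\cA)\simeq\eta_\gamma[-n],
$$
the first isomorphism being the natural map.
\end{lemma}
\proof
Up to a character of the base, the nearby cycles are the extension by zero of
$\prod_{i\in I}\cK_{\alpha_i}(z_i)\,\cL_\psi(\sum\beta_iz_i+Q)$. That character is
the product of $\cL(b(\gamma))$, of the restriction to $\gamma$ of
$\chi'\prod_{i\in I}\cK_{\alpha_i}(t_i)^{-1}$, and of
$\prod_{i\in I}\cK_{\alpha_i}(\nu_i)$.

Diagonalize $Q$ within each group and apply the K\"unneth formula. In each variable
the cohomology is the same with and without supports, and it has rank one and
degree one. A linear term contributes
$\cK_{\alpha_i}(\beta_i)^{-1}(-G(\alpha_i))^{\deg}$. A term $cz_j^2$ contributes
$\cK_\kappa(c\nu_j)(-G(\kappa))^{\deg}$, since $z_j\mapsto-z_j$ acts by $-1$.
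Finally, $\Theta$ reduces to $d(\sum\beta_iz_i+Q)$. Hence $\nu_iB_i(\gamma)$
reduces to $\beta_i$, and $h_\gamma\prod_{j\notin I}\nu_j$ reduces to $\det Q$. This
gives (\ref{eta}).
\qed

\begin{lemma}\label{laxis}
Let $S=\Spec k'[[\theta]]$, where $k'$ is a field and $\rho\in k'^*$. The nearby
cycles of $\cA$ vanish outside the zeros of $\rho\omega+dg$ on $(X\setminus Z)_{k'}$.
Their stalk at a simple zero $\gamma$ is $\eta_\gamma[-n]$.
\end{lemma}
\proof
The first assertion is contained in proposition~\ref{pnull}. For the second we may
assume that $\gamma$ is rational. Write $\rho\omega+dg=\sum A_i\,dt_i$, and put
$s=\theta^{1/2}$ and $y_j=t_j-t_j(\gamma)$ for $j\notin I$. Near $\gamma$ blow up
the ideal
$$
J=(t_i)_{i\in I}+(s,\,y_j)^2_{j\notin I}.
$$
The chart on which $s^2$ generates $J$ is the model of (\ref{disc}) with all $\nu$
equal to $\theta$. Let $y$ be a point of the exceptional fibre outside this chart.
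There are two possibilities.
\begin{enumerate}
\item Some $t_i$ generates $J$ at $y$. Lemma~\ref{lcrit} applies to the coordinate
$t_i$ with $\Delta=\theta$ and $e=\theta/t_i$, because $A_i(\gamma)\ne0$.
\item Some $y_j^2$ generates $J$ at $y$. As $h_\gamma\ne0$, the function $A_l/y_j$
is a unit at $y$ for some $l\notin I$. Lemma~\ref{lcrit} applies to the coordinate
$t_l$ with $\Delta=\theta/y_j$ and $e=\theta/y_j^2$.
\end{enumerate}
So the stalk at $\gamma$ is the cohomology with compact supports of the first
chart.

Write $b-b(\gamma)=[\theta^{-1/P}]c$. The vector $c$ does not depend on $\theta$
and vanishes at $\gamma$. For $l<m-1$ the $l$-th component of $b-b(\gamma)$ is
therefore divisible by $\theta^{1/2-1/p}$ on the chart. Moreover
$dc_{m-1}\equiv\rho\omega+dg$ modulo the square of the maximal ideal of $\gamma$.
Thus $c_{m-1}/\theta$ reduces to $\sum_{i\in I}A_i(\gamma)z_i+Q$, where $2Q$ has
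the matrix $(\partial_lA_j(\gamma))$. Lemma~\ref{ldisc} finishes the proof.
\qed

\proofof{theorem~\ref{t1}}

\noindent\underline{Step 1. Reduction to the first assertion.}
Suppose first that $g(x)=0$. The direct image of $\cF$ under the map of
henselizations induced by $g$ commutes with every base change, because the base is
a trait \cite[1.7]{I2}. It is an extension of the vanishing cycles by a constant
complex, and the constant complex does not contribute to $\Psi_x$. Hence
$\Psi_x[n]$ is Laumon's local Fourier transform ${\cal F}^{(0,\infty')}(\Phi_x)$.
This functor is exact, and for a representation $M$ we have
\cite[2.4.3, 3.5.1.1]{La}
$$
\rk{\cal F}^{(0,\infty')}M={\rm dimtot}\,M,\qquad
\ve_0(M,dt)=(-1)^{{\rm dimtot}M}\det({\cal F}^{(0,\infty')}M)(\theta).
$$
If $g(x)\ne0$, then $\Psi_x$ is only twisted by $\cL_\psi(g(x)/\theta)$, whose value
on $\theta$ is $1$. At a point which is not characteristic, $\Psi_x=0$ by
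proposition~\ref{pnull}, and so $\Phi_x=0$.

It remains to compare $\det W_x$ with (\ref{loc}). We have
$\det({\rm Ind}\,\eta_\gamma)(\theta)=(\delta_\gamma,\theta)_K\,\eta_\gamma(\theta)$.
The form $\Theta$ pulls back to zero on $\Spec K_\gamma$, so there
$$
\res\,\lambda g\,d\log\theta=-\res\,g\,d\lambda=\res\,\lambda\,dg=-\res\,\omega=0 .
$$
The last equality holds because a power of the Cartier operator sends
$a_l^{P_l-1}da_l$ to $da_l$. Thus $\cL_\psi(\lambda g(\gamma))$ has the value $1$ on
$\theta$, and
\begin{equation}\label{detW}
\ve_x(\chi,g)=(-1)^{\rk W_x}\det W_x(\theta).
\end{equation}
From now on we shrink $X$ so that $x$ is the only characteristic point.

\smallskip
\noindent\underline{Step 2. The first case of definition~\ref{dchar}.}
Here we may assume that $D''=\emptyset$. Take $S=\Spec k[[\rho,\theta]]$ and
$S^0=\{\rho\theta\ne0\}$. By proposition~\ref{pnull}, $\cA$ is null on the closed
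fibre outside $x$ and is locally acyclic over $S^0$. Proposition~\ref{pisol} gives
a lisse complex $\cV$ on $S^0$ whose restriction to the diagonal $\rho=\theta$ is
$\Psi_x$. By the first part of that proposition, the restriction of $\cV$ to the
local field of either axis is the cohomology of the nearby cycles along this axis,
taken over the corresponding fibre of $B$.

Consider the branches $\gamma$ as the zeros of $\rho\omega+dg$ over $k((\rho))$
which specialize to $x$. Let $\oo_\gamma$ be the valuation ring of $K_\gamma$.
Formula (\ref{eta}), with $\rho$ and $\theta$ now independent, defines a lisse
sheaf of rank one on $\Spec\oo_\gamma[[\theta]][1/\rho\theta]$. This scheme is
finite \'etale over $S^0$. Let $\cW$ be the sum of the direct images of these
sheaves. Its restriction to the diagonal is $W_x$. Put
$$
\xi=\det(\cV[n])\otimes(\det\cW)^{-1}.
$$

By lemma~\ref{laxis}, $\cV[n]$ and $\cW$ are isomorphic over the local field
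$k((\rho))((\theta))$ of the axis $\theta=0$. So they have the same rank, and $\xi$
extends to a character on $S[1/\rho]$ which is trivial on this axis.

Along the axis $\rho=0$ the complex $\cV$ is tame by proposition~\ref{ptame}. The
same is true for $\det\cW$. Indeed, $\rho/t^R$ is integral at $\gamma$. This is
clear if $x\notin Z$, and otherwise it follows from $(\rho/t^R)\omega_0=-dg$ and
$\omega_0(x)\ne0$. Hence the Witt vector $b(\gamma)$ is regular along $\rho=0$, and
so is its trace, which defines the $p$-part of $\det\cW$. All the other factors of
$\det\cW$ have order prime to $p$, or come from $k$.

Thus $\xi$ is a character of the tame fundamental group of
$\Spec k[[\rho,\theta]][1/\rho]$. By Abhyankar's lemma, this group coincides with
the tame Galois group of the axis $\Spec k((\rho))$. Therefore $\xi=1$. Restriction
to the diagonal proves the theorem in this case.

\smallskip
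\noindent\underline{Step 3. The rank in the second case.}
Put $\theta=\rho\nu$ and consider the plane with coordinates $\rho,\nu$. By
proposition~\ref{pnull}, $\cA$ is null over the whole line $\rho=0$ outside
$x\times\da^1$. Apply proposition~\ref{pisol} to the completions of the plane at
the points $\nu=0$ and $\nu=1$ of this line. We obtain two complexes which are
lisse where $\rho\nu\ne0$. They have the same rank, namely the rank of the nearby
cycles along $\rho=0$ at the generic point of $x\times\da^1$.

By lemma~\ref{laxis} for the axis $\nu=0$, the first complex has rank $(-1)^nd_x$.
The second restricts to $\Psi_x$ on the line $\nu=1$. Moreover, $\Psi_x[n]$ is
concentrated in degree zero, because nearby cycles preserve perversity
\cite[\S4]{I1} and are supported at $x$. So $\Psi_x[n]$ is a representation of
dimension $d_x$. It is now enough to show that $W_x$ is a direct summand of it.

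\smallskip
\noindent\underline{Step 4. The polydiscs in the second case.}
Let $\gamma$ be a branch. The form $\omega_0$ is closed, since $p$ divides $R$. Let
$I'$ index the components of $D'$, and write
$$
w(\gamma)\,\omega_0+dg=\sum_{i\in I'}C_i\,d\log t_i+\sum_{j\notin I'}C_j\,dt_j .
$$
All the $C$ vanish at $\gamma$. As this form is closed, $t_i$ divides
$\partial_lC_i$ for $i\in I'$ and $l\ne i$. The zero at $x$ is simple, so the
numbers $\partial_iC_i(\gamma)$, $i\in I'$, and
$\det(\partial_lC_j(\gamma))_{j,l\notin I'}$ are units. If $i\in I'$ and $r_i=0$,
then $C_i$ is $t_i$ times a unit. Hence $I=\{i\in I':r_i=0\}$.

Take the polydisc (\ref{disc}) with $\nu_i=\theta\,t_i(\gamma)$ for
$i\in I'\setminus I$ and $\nu_j=\theta$ for all other $j$. Put
$u_i=t_i/t_i(\gamma)-1$ if $r_i>0$, and $u_j=t_j-t_j(\gamma)$ for the other
coordinates. Since $|t^R(\gamma)|=|\theta|$ and $r_i\ge p$, we have
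$|t_i(\gamma)|\ge|\theta|^{1/p}$ for $r_i>0$. So on the polydisc
\begin{equation}\label{small}
|u|\le|\theta|^{1/2-1/p},\qquad |\lambda|\,|u|^p\le|\theta|^{p/2-2}<1 .
\end{equation}
This is the only place where we use $p\ge5$.

The components $c_l$ of $b-b(\gamma)$ are power series in $u$ without constant
term, with coefficients bounded by $|\lambda|^{1/P_l}$. By (\ref{small}), the
components with $l<m-1$ reduce to zero on the polydisc, and so do the terms of
$c_{m-1}$ of degree at least $p$. The remaining terms of $c_{m-1}$ are determined
by $dc_{m-1}$, which is congruent to $\Theta=\lambda(w\omega_0+dg)$. Also
$w=w(\gamma)(1+O(|u|^p))$. By (\ref{small}) again, $\Theta$ is congruent to
$\lambda(w(\gamma)\omega_0+dg)$.

Substitute (\ref{disc}) into this form. For $i\in I'\setminus I$ the main term of
$C_i$ is $\partial_iC_i(\gamma)\nu_i^{1/2}z_i$, because the other terms are bounded
by $|\theta^{1/2}t_i(\gamma)|$ or by $|\theta|$. For $j\notin I'$ the variables
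with indices in $I'$ do not contribute to the main term of $C_j$. We find that
$\Theta$ is congruent to
$$
\sum_{i\in I}\partial_iC_i\,dz_i+\sum_{i\in I'\setminus I}\partial_iC_i\,z_i\,dz_i
+\sum_{j,l\notin I'}\partial_lC_j\,z_l\,dz_j ,
$$
with all coefficients taken at $\gamma$. So lemma~\ref{ldisc} applies. The same
formula shows that $\gamma$ is the only zero of the logarithmic form $\Theta$ in
its polydisc. Hence the polydiscs of distinct geometric branches are disjoint:
they have the same radii, since by the simplicity of the zero at $x$ all these
branches are conjugate.

After a finite extension of $K$, the models of these polydiscs are disjoint open
parts of one Galois-stable blow-up of $X\times\Spec k[[\theta]]$ with centre in
the special fibre. Let $A$ be the union of their special fibres. It is open in the
fibre over $x$, so there are equivariant maps
$$
R\Gamma_c(A,R\Psi\cA)\longrightarrow\Psi_x\longrightarrow R\Gamma(A,R\Psi\cA).
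$$
By lemma~\ref{ldisc} their composition is an isomorphism, and both ends are
$W_x[-n]$. With step~3 this gives $\Psi_x[n]\simeq W_x$. Theorem~\ref{t1} is
proved.
\qed

\section{The constant of the functional equation.}

Now let $X$ be projective and let $\chi$ be clean with respect to $D'$. Fix a finite
open covering with Witt vectors as in definition~\ref{dclean}. Let
$\sigma_1,\dots,\sigma_{n+1}$ be sections of a very ample line bundle. Put
$$
X_j=\{\sigma_1=\dots=\sigma_j=0\},\qquad g_j=\sigma_{j+2}/\sigma_{j+1}\quad(j<n).
$$
We consider $g_j$ as a function on $X_j\setminus X_{j+1}$.

\begin{defin}
The sections $\sigma$ are {\em in general position} if the following conditions
hold.
\begin{enumerate}
\item Each $X_j$ is smooth of codimension $j$ and transversal to all strata of $D$,
and $X_{n+1}=\emptyset$. The restriction of $\chi$ to $X_j$ is clean with respect
to $D'\cap X_j$, for the divisor $R|_{X_j}$.
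\item All characteristic points of the functions $g_j$ are admissible.
\end{enumerate}
\end{defin}

For $j<n$ put
$$
\ve_j=\prod_x\ve_x(\chi|_{X_j},g_j),\qquad d_j=\sum_x[k(x):k]\,d_x ,
$$
where $x$ runs over the characteristic points of $g_j$. For the finite scheme
$X_n\subset U$ put $\ve_n=\prod_{x\in X_n}(-\chi(\Fr_x))$ and $d_n=\deg X_n$.

\begin{theo}\label{t2}
For sections in general position we have
\begin{equation}\label{main}
\ve(U,\chi)=\prod_{j=0}^n\Bigl(q^{\,j(j+1)d_j/2}\,\ve_j^{\,j+1}\Bigr)^{(-1)^{n-j+1}} .
\end{equation}
\end{theo}

\begin{prop}\label{pgen}
Suppose that {\rm (G)} holds, and that $p\ge5$ or $D''=\emptyset$. Let the line
bundle be the square of a very ample one. Then all $\sigma$ in a dense open set are
in general position.
\end{prop}

This open set has points over all finite extensions of $k$ of sufficiently large
degree. The determinant of Frobenius over an extension of degree $d$ is the $d$-th
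power of the determinant over $k$. So two extensions of coprime degrees determine
$\ve(U,\chi)$. We understand the following corollary in this sense.

\begin{cons}\label{c2}
Let $p\ge5$. Formula (\ref{main}) computes $\ve(U,\chi)$ for every character which
is clean in the sense of Kato on a smooth projective compactification with simple
normal crossings. It computes $\ve(U,\chi)$ for every character of finite order of
a smooth surface $U$, and in this case it reads
$$
\ve(U,\chi)=q^{\,d_1-3d_2}\;\ve_0^{-1}\,\ve_1^{2}\,\ve_2^{-3}.
$$
\end{cons}
\proof
The first assertion follows from propositions~\ref{pclean} and~\ref{pgen}. By a
theorem of Kato \cite[4.1]{K2}, a character of a surface becomes clean after
finitely many blow-ups of closed points of the boundary.
\qed

By Brauer's induction theorem, this also determines the constants of all Artin
$L$-functions of smooth surfaces for $p\ge5$.

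\begin{cons}\label{c3}
In the situation of theorem~\ref{t2} suppose that $Z=D$. Let $c\in\pi_1^{ab}(U)$ be
the product of the images of the elements $\theta\in K_\gamma^*$ for all branches,
and of the elements $\Fr_x$ for $x\in X_n$, those on $X_j$ being taken with the
exponent $(-1)^{n-j+1}(j+1)$. Then
$$
\ve(U,\chi)=\pm\,G(\kappa)^N\,\chi(c)
$$
for an integer $N$. The sign, $N$ and $c$ do not change when $\chi$ is multiplied by
a character of order prime to $p$.
\end{cons}
\proof
All the sets $I$ are empty, and the branches do not depend on $\chi'$. Use
(\ref{loc}), the Hasse--Davenport relation and the equality $G(\kappa)^2=\pm q$.
\qed

\proofof{proposition~\ref{pgen}}
The conditions are constructible, so we may choose the sections generically one
after another.

A general hyperplane section $H=\{h=0\}$ is transversal to all strata. Let
$y\in H\cap Z$, and let $T$ be the smallest stratum of $D'$ containing $y$. The
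restriction of $\omega_0$ to $H$ vanishes at $y$ only if $y\in N_T$ and $dh|_T$ is
proportional to $\omega_0(y)$. Together with $h(y)=0$ these are $\dim T$
conditions on $h$, while $\dim N_T<\dim T$. So $\chi|_H$ is clean. Condition (G)
also passes to $H$, because $N_{T\cap H}=N_T\cap H$.

It remains to consider one general function $g$ on $X\setminus H$. These functions
realize all $2$-jets at every point. A point $y$ with smallest stratum $T$ is
characteristic if $dg|_T(y)=0$, or if $y\in N_T$ and $dg|_T(y)$ is a multiple of
$\omega_0(y)$. The first possibility imposes $\dim T$ conditions, and the second
imposes $\dim T-1$. So there are finitely many characteristic points.

By the same count, a characteristic point on $D''$ is a general point of a
component of $T\cap D''$ contained in $N_T$, and $dg|_T\ne0$ there. By (G), $p$
divides all the relevant $r_i$. After $y$ and $dg|_T(y)$ are fixed, the derivatives
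of $g$ normal to $T$ and its second derivatives are still arbitrary. So the zero
of $w_0\omega_0+dg$ is simple for general $g$.

Finally, fix a Witt vector of the covering and work over $k(\lambda)$. The
vanishing of $\omega+\lambda\,dg$ at a point of an open stratum $T$ of
$X\setminus Z$ imposes $\dim T$ conditions on $g$. The vanishing of some $B_i$,
$i\in I$, or of $h_\gamma$ imposes one more. Hence all zeros are simple for $g$ in
a dense open set defined over $k(\lambda)$. Such a set contains a dense open set
defined over $k$.
\qed

\proofof{theorem~\ref{t2}}
Write $[X_j]$ for the class of $R\Gamma(X_{j,\bar k},\cF)$ in the Grothendieck
group of Frobenius modules, and let $L$ denote the Tate twist $(-1)$. Put
$$
M_j=[X_j]-(1+L)[X_{j+1}]+L[X_{j+2}] ,
$$
where $[X_j]=0$ for $j>n$. We claim that
\begin{equation}\label{Mj}
\det(-\Fr,M_j)=\ve_j^{(-1)^{n-j}},\qquad \rk M_j=(-1)^{n-j}d_j .
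\end{equation}
For $j=n$ this is clear. For $j<n$ we may change notation and assume that $j=0$.

Let $\tilde X$ be the blow-up of $X_2$, so that $g=g_0$ is a morphism
$\tilde X\to{\mathbb P}^1$. Consider a point of the exceptional divisor or of the
fibre $g^{-1}(\infty)=X_1$. At this point the fibre of $g$ is smooth and
transversal to $D$. If the point lies over $Z$, the restriction of $\omega_0$ to
the fibre is non-zero, because its restriction to $X_2$ or to $X_1$ is non-zero.
So the point is not characteristic. By theorem~\ref{t1}, the complex
${\cal G}=Rg_*\cF$ is lisse at infinity, and its stalk there has the class $[X_1]$.

Let $\cT$ be the complex on the $\lambda$-line with stalks
$R\Gamma_c(\da^1,{\cal G}\otimes\cL_\psi(\lambda t))$. At a point with $t$ and
$\lambda$ finite, this family has no vanishing cycles. At $t=\infty$ its vanishing
cycles are those of the constant sheaf, tensored with ${\cal G}_\infty$. For the
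constant sheaf the cohomology is zero if $\lambda\ne0$, and is the Tate twist
$(-1)$ in degree $2$ if $\lambda=0$. We conclude the following.
\begin{enumerate}
\item The complex $\cT$ is lisse on ${\mathbb G}_m$.
\item At $\lambda=0$ it is unramified up to semisimplification, and the class of
its generic stalk is $[\tilde X]-[X_1]-L[X_1]=M_0$.
\item At $\lambda=\infty$ it is the sum, over the characteristic points $x$, of the
complexes $\Psi_x$ induced from $k(x)((\theta))$ to $k((\theta))$.
\end{enumerate}
Thus $\det\cT$ is a character of the idele class group of $k(\lambda)$, unramified
on $\da^1$. It is trivial on the principal idele $\lambda$. Hence its value on
$\Fr$ at zero equals its value on $\theta$ at infinity. The number
$(-1)^{\rk W}\det W(\theta)$ is unchanged by unramified induction. So
theorem~\ref{t1} and (\ref{detW}) give (\ref{Mj}).

Now $[X]=\sum_j(1+L+\dots+L^j)M_j$, and
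$\det(-\Fr,LM)=q^{\rk M}\det(-\Fr,M)$. Since $\ve(U,\chi)=\det(-\Fr,[X])^{-1}$,
formula (\ref{main}) follows.
\qed

If the Witt vector is global, no auxiliary sections are needed. In the next
theorem $p$ is any odd prime. The quantities $\chi_\gamma$, $h_\gamma$ and
$G_\gamma$ are formed with $\Theta=\omega$ over the finite field $k(\gamma)$.

\begin{theo}\label{t3}
Let $X$ be projective and $\chi=\chi'\cL(a)$, where $a\in\fil_R$ on all of $X$.
Suppose that $\omega_0$, as a section of $\Omega^1(\log D)$, has no zeros on $Z$
and only simple zeros $\gamma$ on $X\setminus Z$. Then
$$
\ve(U,\chi)^{(-1)^{n+1}}=\prod_\gamma(-1)^{n+1}\,G_\gamma\,\kappa(h_\gamma)\,
\chi_\gamma(\Fr_\gamma).
$$
\end{theo}
\proof
Take $g=0$ and $D'=D$ in section~\ref{ss3}. Let $\cV$ be the complex on
${\mathbb G}_m$ with stalks $R\Gamma_c(U_{\bar k},\chi'\cL([\mu^{1/P}]a))$. It is
lisse by proposition~\ref{pnull}, and it is tame at $\mu=0$ by
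proposition~\ref{ptame}. Formula (\ref{eta}) defines a lisse sheaf $\eta_\gamma$ on
${\mathbb G}_m\otimes k(\gamma)$ which is tame at zero. Let $\cW$ be the sum of
the direct images of these sheaves.

By lemma~\ref{laxis}, $\cV[n]$ and $\cW$ are isomorphic over the local field at
$\mu=\infty$. So the quotient of their determinants is lisse on
${\mathbb P}^1\setminus0$, tame at zero and trivial at infinity. Therefore it is
trivial. Evaluate it at $\mu=1$.
\qed

\begin{thebibliography}{99}
\bibitem{AS1} A.~Abbes, T.~Saito {\em Analyse micro-locale $\ell$-adique en
caract\'eristique $p>0$: le cas d'un trait}, Publ. RIMS 45 (2009), 25--74.
\bibitem{AS2} A.~Abbes, T.~Saito {\em Local Fourier transform and epsilon factors},
Compositio Math. 146 (2010), 1507--1551.
\bibitem{De} P.~Deligne {\em Th\'eor\`emes de finitude en cohomologie
$\ell$-adique}, SGA $4\frac12$, Lecture Notes in Math. 569 (1977).
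\bibitem{Gu} Q.~Guignard {\em Geometric local $\ve$-factors in higher dimensions},
arXiv:1908.05888.
\bibitem{I1} L.~Illusie {\em Autour du th\'eor\`eme de monodromie locale},
Ast\'erisque 223 (1994), 9--57.
\bibitem{I2} L.~Illusie {\em Around the Thom--Sebastiani theorem}, with an appendix
by W.~Zheng, Manuscripta Math. 152 (2017), 61--125.
\bibitem{K1} K.~Kato {\em Swan conductors for characters of degree one in the
imperfect residue field case}, Contemp. Math. 83 (1989), 101--131.
\bibitem{K2} K.~Kato {\em Class field theory, ${\cal D}$-modules, and ramification
on higher dimensional schemes, I}, Amer. J. Math. 116 (1994), 757--784.
\bibitem{KL} N.~Katz, G.~Laumon {\em Transformation de Fourier et majoration de
sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).
\bibitem{La} G.~Laumon {\em Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987), 131--210.
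\bibitem{Na} C.~Nakayama {\em Nearby cycles for log smooth families}, Compositio
Math. 112 (1998), 45--75.
\bibitem{Os} D.~V.~Osipov {\em Adelic constructions of direct images for
differentials and symbols}, Mat. Sbornik 188:5 (1997); arXiv:math/9802112.
\bibitem{Pa} A.~N.~Parshin {\em Chern classes, adeles and $L$-functions}, J. reine
angew. Math. 341 (1983), 174--192.
\bibitem{SS} S.~Saito {\em Functional equations of $L$-functions of varieties over
finite fields}, J. Fac. Sci. Univ. Tokyo, Sect. IA 31 (1984), 287--296.
\bibitem{TS} T.~Saito {\em $\ve$-factor of a tamely ramified sheaf on a variety},
Invent. Math. 113 (1993), 389--417.
\bibitem{T1} D.~Takeuchi {\em Characteristic epsilon cycles of $\ell$-adic sheaves
on varieties}, arXiv:1911.02269.
\bibitem{T2} D.~Takeuchi {\em Symmetric bilinear forms and local epsilon factors of
isolated singularities in positive characteristic}, arXiv:2010.11022.
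\bibitem{UYZ} N.~Umezaki, E.~Yang, Y.~Zhao {\em Characteristic class and the
epsilon factor of an \'etale sheaf}, arXiv:1701.02841.
\bibitem{Ya} Y.~Yatagawa {\em Singular support and characteristic cycle of a rank
one sheaf in codimension two}, arXiv:2206.02989.
\end{thebibliography}
\end{document}
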